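\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{setup}[thm]{Setup}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\ol}{\overline}
\newcommand{\olfp}{\ol{\mathbb{F}}_p}
\newcommand{\hh}{\widehat{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Prep}{Prep}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\fl}{fl}

\begin{document}

\title[Small points in characteristic $p$]{Small points and simultaneously preperiodic points for families of rational maps in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

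\begin{abstract}
Let $f$ be a family of rational maps parametrized by an $r$-dimensional variety $X$ over a function field of characteristic $p$, and let $a_0,\ldots,a_r$ be marked points. Assume that $f$ is not conjugate to a polynomial. We prove that $\sum_i \hh_{f_t}(a_i(t)) \ge \ep \max(h(t),1)$ on a dense open subset of $X$, unless the points are dynamically related or some $m$ of them descend, together with $f$, to transcendence degree less than $m$. This is a characteristic $p$ form of the relative dynamical Bogomolov conjecture for marked points, over bases of any dimension. The maps may be inseparable, wildly ramified or postcritically finite. The key idea is a transport inequality on trees, which prevents two marked points with proportional bifurcation measures from having independent orbits. As applications, we obtain analogues for these families of DeMarco's conjecture on simultaneously preperiodic points and of the colliding orbits conjecture of Asgarli and Ghioca.
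\end{abstract}
\maketitle

\section{Introduction}

\subsection{Unlikely intersections in dynamical families}

Preperiodicity of a marked point is a condition of codimension one. In a family of rational maps with $r$ parameters, $r+1$ marked points should therefore seldom be preperiodic together. Baker and DeMarco \cite{BD11} confirmed this for $z^d+c$. DeMarco \cite[Conjecture 6.1]{De16} conjectured that, over $\mathbb{C}$, such parameters can be Zariski dense only if the points are dynamically related; see \cite{DM24} for a more general conjecture. The \emph{relative dynamical Bogomolov conjecture} asks for the same conclusion when the points merely have small canonical height. In characteristic $0$, one-parameter families of polynomials are treated in \cite{BD13, FG22}, and a proof of both conjectures for products of projective lines appears in the recent preprint \cite[Theorem 1.4]{DAO}.

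In characteristic $p$ the statements must be modified, because every point over $\olfp$ is preperiodic for a map over $\olfp$. Complex analysis is also unavailable. We formulate and prove the Bogomolov statement in characteristic $p$ for all families other than polynomials.

\subsection{Previous results}

Let $L$ be an algebraically closed field of characteristic $p$. For $g \in \olfp(z)$ and $\alpha,\beta \in L$, write $\Prep(g;\alpha,\beta)$ for the set of $\lambda \in L$ at which $\alpha$ and $\beta$ are both preperiodic under $g+\lambda$. Ghioca \cite{Ghi24} decided when this set is infinite for monomials. Ghioca and Hsia \cite{GH} and Lee and Nam \cite{LN25} treated further classes of polynomials, and Lee and Nam then obtained the following theorem.

\begin{thm}
(\cite[Theorem 1.1]{LN26}) Let $g \in \olfp[z]$ have degree at least $2$, with $g-g(0)$ not additive. There is an explicit finite group $E_g \subset \olfp$ such that $\Prep(g;\alpha,\beta)$ is infinite exactly when $\alpha,\beta \in \olfp$ or $g(\beta)-g(\alpha) \in E_g$.
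\end{thm}

These proofs evaluate local heights at explicit parameters, and so depend on the shape of the family. A different local tool is the theorem of Ji and Yap \cite[Theorem 1.1]{JY26}, which deduces a dynamical relation from an equality of non-archimedean equilibrium measures. It concerns constant maps and requires residue characteristic $0$ and a positive Lyapunov exponent.

\subsection{Main results}

\begin{setup}\label{setup}
Let $k$ be an algebraically closed field of characteristic $p>0$ and let $F$ be an extension of $k$. Let $f \in F(z)$ have degree $d \ge 2$, and assume that $f$ is not conjugate over $\ol F$ to a polynomial. Let $a_0,\ldots,a_r \in \PP(F)$.
\end{setup}

The points are \emph{dynamically related} if the orbit of $(a_0,\ldots,a_r)$ under $f \times \cdots \times f$ is not Zariski dense in $(\PP_{\ol F})^{r+1}$. For $I \subseteq \{0,\ldots,r\}$, let $\delta(I)$ be the least transcendence degree over $k$ of a subfield of $\ol F$ over which some conjugate of $(f,(a_i)_{i \in I})$ is defined. We call the points \emph{independent over $k$} if they are not dynamically related and $\delta(I) \ge |I|$ for all $I$.

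\begin{thm}\label{thm_gap}
Let $K$ be the function field of a curve over $k$, and let $X$ be a geometrically integral quasi-projective variety of dimension $r$ over $K$, with a Weil height $h$. Under Setup \ref{setup} with $F=K(X)$, assume that $a_0,\ldots,a_r$ are independent over $k$. Then there are $\ep>0$ and a dense open subset $X^0 \subseteq X$ such that
$$
\sum_{i=0}^r \hh_{f_t}(a_i(t)) \ge \ep \max(h(t),1) \qquad \text{for all } t \in X^0(\ol K).
$$
\end{thm}

For preperiodic parameters the ground field can be arbitrary.

\begin{thm}\label{thm_prep}
Let $X$ be an irreducible variety of dimension $r$ over $L$. Under Setup \ref{setup} with $k=\olfp$ and $F=L(X)$, let $\Prep$ be the set of $t \in X(L)$ at which all $a_i(t)$ are preperiodic under $f_t$.
\begin{enumerate}
\item[(a)] If $\Prep$ is Zariski dense, then $a_0,\ldots,a_r$ are not independent over $\olfp$.
\item[(b)] Let $r=1$, and assume that neither $(f,a_0)$ nor $(f,a_1)$ is conjugate to a pair defined over $L$. Then $\Prep$ is infinite if and only if $a_0,a_1$ are dynamically related or $\delta(\{0,1\}) \le 1$.
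\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
Let $g \in \olfp(z) \setminus \olfp[z]$ have a pole of order $m \ge 2$ at $\infty$, with $p \nmid m$. Let $\alpha,\beta \in L$ not be poles of $g$. Then $\Prep(g;\alpha,\beta)$ is infinite exactly when $\alpha,\beta \in \olfp$ or $g(\alpha)=g(\beta)$.
\end{cor}

\begin{rmk}\label{rmk_normal}
After a finite extension of $F$ and a change of coordinate, we may assume that $0,1,\infty$ are preperiodic. If a conjugate of $f$ is defined over an algebraically closed field $E$, then so are its preperiodic points, and hence so is the conjugating map. In this coordinate, $\delta(I)$ is therefore the transcendence degree of $k(f,(a_i)_{i \in I})$ over $k$.
\end{rmk}

We describe the proof. If Theorem \ref{thm_gap} fails, then $X$ contains curves on which two marked points $x,y$ have proportional bifurcation measures at a place of bad reduction. Unless their orbits lie in a fixed hypersurface, equidistribution makes $f^n(x)$ and $f^n(y)$ asymptotically independent. We deduce that these two functions vary on almost disjoint parts of the Berkovich curve. The main new ingredient, Lemma \ref{lem_tree}, shows that this cannot happen on a tree. The argument uses neither repelling periodic points nor critical points.

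Two kinds of local dynamics escape it. Tent maps are excluded by counting the rank of a value group. Polynomial-like maps are handled with an auxiliary polynomial, in the spirit of Nevanlinna's five-value theorem. This step needs a fixed point with infinite backward orbit, and it fails for polynomials. Our results thus complement \cite{Ghi24, GH, LN25, LN26} and do not contain them.

The resulting relations have degree bounded independently of the curve, so the ratio of the heights of $x$ and $y$ lies in a discrete set. For $r \ge 2$ we construct curves on which this ratio accumulates.

\subsection{Colliding orbits problem}

Asgarli and Ghioca \cite[Conjecture 2.6]{AG25} proposed necessary conditions for two orbits in a family of polynomials to pass through a common target infinitely often. Such parameters have small height, so our method gives the analogous statement for the other rational maps.

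\begin{thm}\label{thm_col}
Let $X$ be an irreducible curve over $L$. Let $f$ be as in Setup \ref{setup} with $F=L(X)$, and let $a_0,a_1,b \in \PP(F)$. Assume that for infinitely many $t \in X(L)$ there are $m,n \ge 1$ with $f_t^m(a_0(t))=f_t^n(a_1(t))=b(t)$. Then at least one of the following holds:
\begin{enumerate}
\item[(a)] $a_0$ and $a_1$ are dynamically related;
\item[(b)] $b=f^n(a_i)$ for some $i \in \{0,1\}$ and $n \ge 1$;
\item[(c)] a conjugate of $(f,a_0,a_1,b)$ is defined over a field of transcendence degree at most $1$ over $\olfp$.
\end{enumerate}
\end{thm}

\subsection{Outline of the paper}

Section \ref{Sec2} contains the global tools and Section \ref{Sec3} the local ones. The uniform relation along curves is established in Section \ref{Sec4}. We prove Theorems \ref{thm_gap} and \ref{thm_prep} and Corollary \ref{cor} in Section \ref{Sec5}, and Theorem \ref{thm_col} in Section \ref{Sec6}. For points denoted by $x$ or $y$, we write $x_n=f^n(x)$ and $y_n=f^n(y)$.

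\section{Dynamics and heights}\label{Sec2}

We use Baker's theorem \cite{Ba09}: over a function field, a point of canonical height $0$ is preperiodic, unless the map and the point become constant after a change of coordinate over the algebraic closure.

\subsection{Canonical classes}\label{ss:classes}

Let $S$ be a normal projective variety over $k$ with function field $F$. Choose homogeneous lifts $\sF$ of $f$ and $A$ of $x \in \PP(F)$. Choose an effective very ample divisor $H$ off which these lifts are regular, the resultant of $\sF$ is a unit, and $A$ does not vanish. On a model isomorphic to $S$ off $H$, let $D_x^{(n)}$ be the $\mathbb{Q}$-Cartier divisor whose order along a prime divisor $E$ is $-d^{-n}\min \operatorname{ord}_E \sF^n(A)$. Its class is $d^{-n}x_n^*\mathcal{O}(1)$, so it is nef with square zero. Tate's telescoping argument gives
\begin{equation}\label{eq_tate}
-Cd^{-m}H \le D_x^{(n)}-D_x^{(m)} \le Cd^{-m}H \qquad (n \ge m).
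\end{equation}
Hence intersection numbers converge on every subvariety not contained in $H$. We denote the limit class by $D_x$ and put $D_i=D_{a_i}$. The degree of $D_x$ on a curve is the canonical height of $x$ over that curve. If $x$ is preperiodic on $Y$, then all intersection numbers on $Y$ involving $D_x$ vanish.

Let $M,M'$ be nonnegative combinations of such classes with $M^s>sM^{s-1}M'$, where $s=\dim S$. By Siu's inequality, $M^{(n)}-M'^{(n)}-2\ep H$ is big for some $\ep>0$ and all large $n$. By \eqref{eq_tate}, there is a proper closed subset $B \subset S$ such that, for curves $Z$ and subvarieties $Y$ not contained in $B$,
\begin{equation}\label{eq_big}
(M-M') \cdot Z \ge \ep H \cdot Z \qquad \text{and} \qquad M^{\dim Y} \cdot Y>0 .
\end{equation}
We also use this notation for varieties over $\ol K$.

\begin{lem}\label{lem_det}
Let $\dim S=r+1$ and $D_0 \cdots D_r=0$. If $a_r$ is not preperiodic, but is preperiodic on a prime divisor $Y \not\subset H$, then $D_0 \cdots D_{r-1} \cdot Y=0$.
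\end{lem}

\begin{proof}
We use a basis of the kind introduced by Baker \cite{Ba06}. Let $R=d^J$. Consider the $R$ forms $P=\prod_{j<J} m_j \circ \sF^j$, where each $m_j$ is a monomial of degree $d-1$. The bundle $f_*\mathcal{O}(-1)$ has no cohomology, so $f_*\mathcal{O}(d-1)$ is trivial. By induction on $J$, these forms are a basis in degree $R-1$.

Let $A$ lift $a_r$ and put $A_n=\sF^n(A)$. Then $\Phi=\det(P(A_n))_{P,\,n<R}$ is the product of $\prod_{n<n'<R}A_n \wedge A_{n'}$ and a nonzero function regular off $H$. So $\Phi \ne 0$ and $\operatorname{ord}_Y \Phi \ge c_0R^2$ for large $J$, with $c_0>0$ fixed. By \eqref{eq_tate}, the divisor $\operatorname{div}P(A_n)+(R-1)d^nD_r^{(m)}+CdJH$ is effective for large $m$. Hence so is $\operatorname{div}\Phi+c_JD_r^{(m)}+CdJRH$, where $c_J$ does not depend on $m$. Intersecting with $D_0^{(m)} \cdots D_{r-1}^{(m)}$ and letting $m \to \infty$ gives $c_0R^2\, D_0 \cdots D_{r-1} \cdot Y=O(JR)$. Now let $J \to \infty$.
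\end{proof}

\subsection{Poles and proximity of iterates}

The next lemma rests on Mason's argument \cite{Ma84}. Nonconstant cross-ratios of preimages are used for a similar purpose in \cite{CHT}.

\begin{lem}\label{lem_abc}
Let $E$ be a function field of one variable over a finitely generated extension of $k$. Let $f \in E(z) \setminus k(z)$ fix $\infty$. Assume that $T=f^{-j}(\infty)$ lies in $\PP(E)$, contains $0$ and $1$, and has more than $2d$ elements. Let $x \in \PP(E)$ have canonical height $\hh(x)>0$, and let $R_x(n)$ be the degree of the reduced polar divisor of $x_n$. Then there is a power $q_x$ of $p$ such that, for large $n$, $x_n$ is a $q_x$-th power and
$$
d^{n-j}\hh(x)-O(1) \le q_xR_x(n) \le d^n\hh(x)+O(1).
$$
\end{lem}

\begin{proof}
The values of $f$ at $2d+1$ points determine it through linear equations. Since $f(T) \subseteq T$, the map $f$ is defined over every subfield containing the finite points of $T$. As $\bigcap_e E^{p^e}=k$, there is a largest power $q=q_x$ of $p$ such that $T \cup \{x_n\} \subset \PP(E^q)$ for some $n$, and then for all large $n$. The upper bound follows from $\deg x_n=d^n\hh(x)+O(1)$.

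By maximality, for each large $n$ we can write $x_n=\lambda u^q$ with $\lambda \in T \setminus \{0,\infty\}$ and $u \notin E^p$. Fix a basis of the $k$-derivations of $E$; one of its members satisfies $\partial u \ne 0$. Up to a divisor independent of $n$, the functions $\partial u/u$ and $\partial u/(u-1)$ have only simple poles, at places where $u \in \{0,1,\infty\}$. Their quotient has the same degree as $u$, so these places have total degree at least $\deg u-O(1)$. Outside a fixed finite set, they are poles of $x_{n+j}$.
\end{proof}

If $f$ is conjugate neither to a polynomial nor to a map over $k$, then each fixed point has infinite backward orbit. The hypotheses on $f$ can then be arranged by a finite extension and a change of coordinate. So a point of positive height over a curve is preperiodic at infinitely many parameters.

\begin{lem}\label{lem_prox}
Let $F=k(S)$, and assume that $f$ is conjugate neither to a polynomial nor to $z^{-d}$. Let $x,y \in \PP(F)$ be non-preperiodic, with $x_n \ne y_n$ for all $n$. Let $\ell$ be minus the logarithm of the chordal distance at a divisorial valuation of $F$. Then $\{n : \ell(x_n,y_n) \ge \ep d^n\}$ has density zero for every $\ep>0$.
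\end{lem}

\begin{proof}
Let $0 \le u_n=O(d^n)$ and $1 \le \vartheta<d$. Suppose that for each $j$ we have $u_{n+j} \le \vartheta^ju_n+o(d^n)$ whenever $u_n \ge \ep d^n$ and $n$ avoids a set of density zero. There is then a fixed $j_0$ such that, for any $j$, almost every element $n$ of $\{n: u_n \ge \ep d^n\}$ is followed by the gap $[n+j_0,n+j]$. So this set has density zero. We apply this observation twice; the bound $O(d^n)$ comes from degrees.

First let $u_n=\ell(x_n,q)$ with $q \in \PP(\ol F)$ fixed. If $u_n$ is large and $f^j(q) \ne q$, then $u_{n+j}=O(1)$. If $u_n$ is large and $f^j(q)=q$, then $u_{n+j}=\deg_q(f^j)u_n+O(1)$. By hypothesis $f$ has no totally ramified cycle, so the observation applies.

Next write $(f \times f)^*\Delta=e\Delta+\Delta'$, where $\Delta$ is the diagonal and $e<d$ is the inseparable degree of $f$. The set $\Delta \cap \Delta'$ is finite. By the first case, the smaller of the local heights of $(x_n,y_n)$ along $\Delta$ and $\Delta'$ is $o(d^n)$ on a set of density one. Thus $u_n=\ell(x_n,y_n)$ satisfies $u_{n+1}=eu_n+o(d^n)$ on that set whenever $u_n \ge \ep d^n$. As $\ep$ is arbitrary, this can be iterated, and the observation applies with $\vartheta=e$.
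\end{proof}

\subsection{Equidistribution}

\begin{setup}\label{setup2}
The field $k$ is countable and $K$ is the function field of a curve over $k$. The variety $X$ is affine and geometrically integral of dimension $r \ge 1$ over $K$, and $F=K(X)$. Each $f_t$ has degree $d$ and is not conjugate to a polynomial. We have $D_1 \cdots D_r>0$ on $X$. Finally, $v$ is a place of $\ol K$ with $\log|\ol K^*|=\mathbb{Q}$, and no map $f_w$ with $w$ in the Berkovich space $X^\an$ over $\mathbb{C}_v$ has potential good reduction.
\end{setup}

In particular, no $f_t$ is conjugate to a map over $k$. We call $t \in X(\ol K)$ \emph{special} if $a_1(t),\ldots,a_r(t)$ are preperiodic.

\begin{lem}\label{lem_slice}
For each proper closed $B \subset X$ and $0 \le j \le r$, there is a $j$-dimensional subvariety $Y \not\subset B$ of $X_{\ol K}$ on which $a_{j+1},\ldots,a_r$ are preperiodic. In particular, special points are Zariski dense.
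\end{lem}

\begin{proof}
Enlarge $B$ so that \eqref{eq_big} holds for $M=D_1+\cdots+D_r$, and use descending induction on $j$. Given $Y$ of dimension $j \ge 1$, we have $D_1 \cdots D_j \cdot Y>0$. So $a_j$ has positive height on a general complete intersection curve in $Y$. Lemma \ref{lem_abc} gives a point of $Y \setminus B$ at which $a_j$ satisfies a preperiodicity equation. Take a component through that point of the divisor cut out by this equation.
\end{proof}

Let $\mu_w$ be the equilibrium measure of $f_w$. Its potential $G=\lim d^{-n}\log\|\sF^n\|$ is jointly continuous, and $\mu_w$ depends continuously on $w$ \cite{Po22}. A \emph{test function} is a compactly supported continuous function $\Psi$ on the $e$-fold topological fibre product of $(X \times \PP)^\an$ over $X^\an$, where $e \ge 0$. Put $\ol\Psi(w)=\int \Psi\, d\mu_w^{\otimes e}$.

\begin{prop}\label{prop_equi}
There is a probability measure $\m$ on $X^\an$ with the following property. Given a test function $\Psi$ and $\ep>0$, there is a hypersurface $W \subset X \times (\PP)^e$ such that the average of $\Psi$ over the Galois orbit of $(t,z_1,\ldots,z_e) \notin W$ is within $\ep$ of $\int \ol\Psi\, d\m$ whenever $t$ is special and all $z_i$ are preperiodic for $f_t$.
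\end{prop}

\begin{proof}
We use \cite[Theorem 5.4.3]{YZ}, which holds over function fields of one variable in any characteristic. It states that, for a nef adelic line bundle with positive geometric degree on a quasi-projective variety, the Galois orbits of a generic sequence whose heights tend to the height of the variety equidistribute to the normalized curvature measure.

Apply it to the sum of the canonical adelic bundles of $a_1,\ldots,a_r,z_1,\ldots,z_e$. Its geometric degree is $(r+e)!\,D_1 \cdots D_r>0$. The variety has height $0$, since a product of $r+e+1$ of these classes has a repeated factor. As $\ol K$ is countable, we obtain the assertion with some limit measure for each $e$. Let $\m$ be the one for $e=0$.

To identify the limit, let $z_e$ run through infinitely many preperiodic points, then $z_{e-1}$, and so on. Finally let $t$ run through a generic sequence of special points. Such points eventually avoid $W$, and equidistribution on $\PP$ shows that the iterated limit is $\int \ol\Psi\, d\m$.
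\end{proof}

The proposition applies compatibly to finite covers of dense open subsets of $X$, over finite extensions of $K$. Hence $\m$ lifts to a probability measure on the space $\Omega$ of absolute values on $\ol F$ extending $v$. We allow test functions on all these covers.

Suppose that $x \in \PP(F)^e$ has Zariski dense orbit and is preperiodic at a Zariski dense set of special points. Choose a subsequence of the orbit that meets each hypersurface finitely often. Along it,
\begin{equation}\label{eq_orbit}
\int_E \Psi(w,x_n(w))\, d\m \longrightarrow \int_E \ol\Psi\, d\m \qquad \text{for every Borel set } E.
\end{equation}
For $E=\Omega$ this follows by applying Proposition \ref{prop_equi} to the points $(t,x_n(t))$. In general, approximate the indicator function of $E$ in $L^1(\m)$.

Now let $Z$ be the normalization of an irreducible curve in $X_{\ol K}$, and let $x \in \PP(\ol K(Z))$ have height $\hh(x)=D_x \cdot Z>0$. Its \emph{bifurcation measure} on $Z^\an$ is $\m_x=\Delta G(A)$, where $A$ is a local lift of $x$. Setup \ref{setup2} holds for $(Z,x)$ over a finite extension of $K$, with measure $\m_x/\hh(x)$.

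We call $(Z,x,y)$ a \emph{special triple} if $x$ and $y$ have positive height and are both preperiodic at infinitely many points of $Z$ that are special in $X$. Its \emph{ratio} is $c=\hh(x)/\hh(y)$.

\begin{lem}\label{lem_triple}
For a special triple, $\m_x=c\,\m_y$, and this measure has no atoms. For all but finitely many $t \in Z(\ol K)$, the point $x(t)$ is preperiodic if and only if $y(t)$ is.
\end{lem}

\begin{proof}
The equality follows from equidistribution on $Z$. Suppose that $w$ is an atom. On a finite cover, choose $\Psi$ nonconstant on the support of $\mu_w$. Applying \eqref{eq_orbit} on $Z$ to $\Psi$ and $\Psi^2$, with $E=\{w\}$, shows that $\Psi$ has variance $0$ under $\mu_w$, a contradiction.

On a surface over $k$ with generic fibre $Z$, we have $D_xD_y=0$ by \eqref{eq_big}. The last assertion follows from Lemma \ref{lem_det} and Baker's theorem.
\end{proof}

\section{Local analysis}\label{Sec3}

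We use potential theory on Berkovich curves \cite{BR10, Th05}. A prime denotes the derivative with respect to hyperbolic length, and $\Delta$ is the sum of outgoing slopes. For differences of bounded subharmonic functions, Green's formula gives $\int \phi\, \Delta\psi=-\int \phi'\psi'$ up to boundary terms.

\subsection{A transport inequality on trees}

Let $T$ be a finite metric tree. For a signed measure $\nu$ of total mass $0$ on its vertices, the \emph{flux} $\fl(\nu)$ on an edge is the absolute value of the mass on either side of that edge.

\begin{lem}\label{lem_tree}
Let $\sigma_i,\tau_i$ be finitely many positive measures of mass $M$ on the vertices of $T$, and let $(\lambda_i)$ be a probability vector. Put
$$
P=\max_{i,j}\fl(\sigma_i-\sigma_j), \qquad Q=\max_{i,j}\fl(\tau_i-\tau_j), \qquad R=\fl\Big(\sum_i\lambda_i(\sigma_i-\tau_i)\Big).
$$
Let $A,B:T \to \mathbb{R}^m$ be piecewise linear, $z_i \in \mathbb{R}^m$ and $\eta>0$. Assume that
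\begin{enumerate}
\item[(i)] $\sum_i\lambda_i\delta_{z_i}$ gives mass at most $1/8$ to each closed ball of radius $2\eta$;
\item[(ii)] $\sigma_i(\|A-z_i\|>\eta) \le M/8$ and $\tau_i(\|B-z_i\|>\eta) \le M/8$ for all $i$.
\end{enumerate}
Then $\int_T \big(\|A'\|(Q+R)+\|B'\|(P+R)\big) \ge \eta M/2$.
\end{lem}

\begin{proof}
We may take $M=1$. Two probability measures on the vertices have a coupling in which no edge is crossed in both directions, namely one minimizing the expected distance. Each edge is then crossed with probability equal to the flux of their difference.

Place a root at the top of $T$, and let $T_u$ be the subtree with top vertex $u$. The quantity $\min_i\sigma_i(T_u)$ is at least the sum of its values at the children of $u$. So there is a probability measure $\sigma$ with $\sigma(T_u)=\min_i\sigma_i(T_u)$ for all $u$.

Choose $\ol u$ with law $\sigma$ and, independently, $i$ with law $(\lambda_i)$. Then choose $u$ with law $\sigma_i$, coupled to $\ol u$ as above. The arc from $u$ to $\ol u$ goes upward, and it crosses each edge with probability at most $P$. By (i) and the independence of $i$ and $\ol u$, we have $\|A(\ol u)-z_i\|>2\eta$ with probability at least $7/8$. By (ii), $\|A(u)-A(\ol u)\| \ge \eta$ with probability at least $3/4$.

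Construct $v,\ol v$ in the same way from the $\tau_i$ and $B$. Couple the two constructions so that $[u,v]$ crosses each edge with probability $R$. Upward arcs from $u$ and $v$ merge at the top of $[u,v]$. Therefore
$$
[u,\ol u] \subseteq [u,v] \cup [v,\ol v] \qquad \text{or} \qquad [v,\ol v] \subseteq [u,v] \cup [u,\ol u].
$$
With probability at least $1/2$, it follows that
$$
\int_{[u,v] \cup [v,\ol v]}\|A'\|+\int_{[u,v] \cup [u,\ol u]}\|B'\| \ge \eta .
$$
Taking expectations proves the lemma.
\end{proof}

\subsection{Two exceptional kinds of maps}

Let $\sP$ be the Berkovich projective line over a complete algebraically closed non-archimedean field. Let $f$ have degree $d$ and no potential good reduction. By \cite{FR10}, its equilibrium measure $\mu$ is mixing, has no atoms, satisfies $f^*\mu=d\mu$, and has the Julia set $J$ as its support. Moreover, $d^{-n}f^{n*}\delta_\xi \to \mu$ for every non-classical point $\xi$.

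Let $\gamma$ be the symmetric kernel with $\Delta\gamma(\xi,\cdot)=\delta_\xi-\mu$ and $\int\gamma(\xi,\cdot)\,d\mu=0$. Counting preimages with multiplicity, we have
\begin{equation}\label{eq_kernel}
\gamma(\xi,f(z))=\sum_{f(\zeta)=\xi}\gamma(\zeta,z).
\end{equation}

We call $f$ a \emph{tent map} if $J$ is a segment with type II endpoints, $\mu$ is normalized length on $J$, and $d=m^2$ for an integer $m$ such that the retraction $\theta:\sP \to J \cong [0,1]$ satisfies $\theta(f(z)) \equiv \pm m\theta(z) \pmod{\mathbb{Z}}$ for each $z$. The next lemma is a consequence of the rigidity theorem of Favre and Rivera-Letelier \cite{FR25}. We include a direct proof.

\begin{lem}\label{lem_tent}
If $f$ is not a tent map, then the restriction of $\mu$ to every segment is singular with respect to length.
\end{lem}

\begin{proof}
Suppose that some restriction is not singular. By ergodicity, for each $\ep>0$ there is a finite subtree $T$ with $\mu(T)>1-\ep$.

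Suppose that three directions $B_1,B_2,B_3$ at a point $\xi$ meet $J$. A component of $f^{-n}(B_i)$ has measure $d^{-n}\mu(B_i)$ times the sum of the multiplicities of $f^n$ in the inward directions at its boundary points. At most two directions at a point meet $T$, unless it is a branch point of $T$. The branch points in $f^{-n}(\xi)$ have total multiplicity $o(d^n)$, since $\mu$ has no atoms. Hence
$$
\sum_{i=1}^3 \frac{\mu(T \cap f^{-n}(B_i))}{\mu(B_i)} \le 2+o(1),
$$
which is false for small $\ep$. So the convex hull of $J$ is a segment $I$.

Each component of $\sP \setminus I$ maps onto an open disc missing $J$, and hence missing $I$. Thus $f^{-1}(I) \subseteq I$. At a preimage of an interior point of $I$, each of the two directions along $I$ has exactly one preimage direction, of full multiplicity. So the preimage of the interior of $I$ is a union of intervals, mapped bijectively onto it with slopes $\pm m_j$, where $\sum m_j=d$. There are at least two intervals, as the endpoints of $I$ cannot form a totally invariant subset of $J$. This forces $I$ to have finite length.

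The cylinder with itinerary $j_1,\ldots,j_n$ has measure $\prod(m_{j_i}/d)$ and relative length $\prod(1/m_{j_i})$. At a point where $\mu$ has positive finite density, we get $m_{j_n}^2/d \to 1$. Almost every itinerary contains every digit infinitely often, so $m_j=\sqrt d$ for all $j$. The intervals therefore fill $I$, and $\mu$ and $\theta$ are as required. Finally, the endpoints of $I$ land on a non-classical cycle of local degree at least $2$, so they are of type II \cite[Chapter 10]{BR10}.
\end{proof}

We call $f$ \emph{polynomial-like} if it has an attracting classical fixed point $q$ such that $\Gamma=-\gamma(\cdot,q)$ is nonnegative, $\{\Gamma>0\}$ is the basin of $q$, and $\Gamma \circ f=d\Gamma$ on $\{\Gamma \le \ep\}$ for some $\ep>0$. The following lemma is reminiscent of Lopes's characterization of complex polynomials \cite{Lo86}.

\begin{lem}\label{lem_poly}
Let $\nu \ne \mu$ be a probability measure whose potential $h=\int\gamma(\cdot,z)\,d\nu(z)$ is bounded and vanishes $\mu$-almost everywhere. Then $f$ is polynomial-like.
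\end{lem}

\begin{proof}
With $h^+=\max(h,0)$, we have $\int|(h^+)'|^2=-\int h^+\,d\nu \le 0$. So $h \le 0$, and $h=0$ on $J$ by upper semicontinuity. For piecewise linear $\phi \ge 0$,
$$
\int \phi e^{nh}\,\Delta h \le -\int \phi' e^{nh}h' \longrightarrow 0 .
$$
Hence $\nu \le \mu$ on $J$, and some Fatou component $V$ has $\nu(V)>0$.

Each component $B$ of $\sP \setminus \ol V$ is a disc with boundary point in $J$. The slope of $h$ into $B$ is $\mu(B)-\nu(B)$, and it is nonpositive. Summing over $B$ gives $\mu(\partial V) \ge \nu(V)>0$.

The boundaries of two Fatou components share at most one point, and $\mu(\partial f(V)) \ge \mu(\partial V)$. So the orbit of $V$ contains a periodic component. By mixing, its boundary has full measure. It is therefore the only component whose boundary has positive measure, and it equals $V$ and $f(V)$. Any component mapping onto $V$ has boundary of measure at least $1/d$, so $f^{-1}(V)=V$. By Rivera-Letelier's classification \cite[Chapter 9]{Ben19}, a fixed component on which $f$ is not injective is the immediate basin of an attracting fixed point $q$.

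Now $\nu$ is carried by $V \cup J$, and mixing gives $f^n_*\nu \to \nu(V)\delta_q+\nu(J)\mu$. The potentials of $f_*^n\nu$ are nonpositive by \eqref{eq_kernel}, so $\Gamma \ge 0$. Having mean zero, $\Gamma$ vanishes on $J=\partial V$, and hence off $V$. It is positive on $V$ by the minimum principle.

For small $\ep$, the set $\{\Gamma<2\ep\}$ is a union of open discs, each meeting $J$ and missing $f^{-1}(q)$. On each of them $\Gamma \circ f-d\Gamma$ is harmonic, hence constant, hence zero.
\end{proof}

\section{A uniform relation along curves}\label{Sec4}

\begin{prop}\label{prop_unif}
Under Setup \ref{setup2}, assume that $f_w$ is not a tent map for some $w \in \Omega$ in the support of $\m$. Then there is a hypersurface $W \subset X \times (\PP)^2$ with the following property. For every special triple $(Z,x,y)$ with ratio in $[1/d,d]$, the graph of $(x_n,y_n)$ over $Z$ lies in $W$ for all large $n$.
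\end{prop}

Fix such a $w$, and let $\sP,\mu,\gamma$ refer to $f_w$ over the completion of $\ol F$. We may pass to finite covers of open subsets of $X$. We may also ignore curves in a fixed proper closed subset, by adding its preimage to $W$.

\subsection{The case where $f_w$ is not polynomial-like}

Suppose that the proposition fails.

\smallskip\noindent\emph{Step 1: passage to the fibre over $w$.}
Choose affine covers $X_j$ as above whose coordinate rings exhaust $\ol F$, and relatively compact neighbourhoods $U_j \subset X_j^\an$ shrinking to $w$. We define each $U_j$ by finitely many inequalities $\log|\phi|<s$ with $s$ irrational, so that $\m(\partial U_j)=0$.

A pair $\zeta=(q,s) \in \ol F \times \mathbb{R}$ gives the point of $\sP$ with centre $q$ and radius $e^s$. For large $j$, the function
$$
\gamma_\zeta(z)=\max(\log|z-q|,s)-G(z,1)+\text{const}
$$
is continuous on $(X_j \times \PP)^\an$. We choose the constant so that it restricts to $\gamma(\zeta,\cdot)$ on $\sP$. Let $\mathcal{T}$ be the span of these functions and the constants; it is dense in $C(\sP)$. By compactness, the supremum of a continuous function over $U_j$ tends to its supremum on $\sP$.

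Since the proposition fails, for any hypersurface there is a special triple with ratio in $[1/d,d]$ whose graphs avoid lying in it for infinitely many $n$. Apply this on $X_j$ to hypersurfaces from Proposition \ref{prop_equi}, with more and more test functions and sufficiently small errors. Replace each resulting triple by the disjoint union $(Z_j,x,y)$ of its Galois conjugates. Let $c$ be its ratio and $\mathcal{N}_j$ the infinite set of times.

Let $O_j \subset Z_j^\an$ be the preimage of $U_j$, and put $N=d^n\m_x(O_j)$. Using nonprincipal ultrafilters, define
$$
\Lim u_{j,n}=\lim_j\lim_{n \in \mathcal{N}_j} u_{j,n}/N .
$$
Integrals under $\Lim$ are taken over $O_j$. Galois orbits of special points equidistribute to the normalization of $\m_x$, so our choices ensure $N>0$ and
\begin{equation}\label{eq_indep}
\Lim \int \phi(x_n)\psi(y_n)\, d^n\m_x=\int\phi\,d\mu\int\psi\,d\mu \qquad (\phi,\psi \in \mathcal{T}).
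\end{equation}

Let $\sigma_\zeta$ be the pullback by $x_n-q$ of the Dirac mass at the point with centre $0$ and radius $e^s$. Let $\tau_\zeta$ be $c$ times its pullback by $y_n-q$. These positive measures have finite support, and
\begin{equation}\label{eq_lap}
\Delta\gamma_\zeta(x_n)=\sigma_\zeta-d^n\m_x, \qquad c\,\Delta\gamma_\zeta(y_n)=\tau_\zeta-d^n\m_x .
\end{equation}

The boundary of $O_j$ consists of finitely many type III points. After removing finitely many more such points and discarding components of measure zero, we may assume that $O_j$ is a finite union of trees of positive measure.

All boundary terms in Green's formula are negligible. Indeed, fix $j$ and let $u_n$ be uniformly bounded with $\Delta u_n \ge -Cd^n\m_x$. Then $d^{-n}\Delta u_n+C\m_x \to C\m_x$ weakly. As $\m_x$ has no atoms, $d^{-n}\Delta u_n$ has small total variation on a small annulus around a boundary point. The slope of $d^{-n}u_n$ along that annulus is thus almost constant, while $d^{-n}u_n \to 0$. So the boundary slopes of $u_n$ are $o(d^n)$.

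In particular, $\Lim\sigma_\zeta(O_j)=\Lim\tau_\zeta(O_j)=1$. Also $\Lim\int|\phi(x_n)'|^2$ and $\Lim\int|\phi(y_n)'|^2$ are finite for $\phi \in \mathcal{T}$.

We will approximate $\mu$ by $\omega=d^{-m}f^{m*}\delta_\zeta=\sum_i\lambda_i\delta_{\zeta_i}$, where $\zeta$, and hence each $\zeta_i=(q_i,s_i)$, is of type III in $\sP$. By \eqref{eq_kernel}, the norm $\ep$ of $e=\sum_i\lambda_i\gamma_{\zeta_i}$ on $\sP$ tends to $0$ as $m \to \infty$. Green's formula and \eqref{eq_lap} give
\begin{equation}\label{eq_small}
\Lim\int\big(|e(x_n)'|^2+|e(y_n)'|^2\big)=O(\ep).
\end{equation}
The only point of $\sP$ with $\log|z-q_i|=s_i$ is $\zeta_i$. So for continuous $\phi$, uniformly in $n$ as $j \to \infty$,
\begin{equation}\label{eq_support}
\phi(x_n) \to \phi(\zeta_i) \text{ on } O_j \cap \operatorname{supp}\sigma_{\zeta_i}, \qquad \phi(y_n) \to \phi(\zeta_i) \text{ on } O_j \cap \operatorname{supp}\tau_{\zeta_i}.
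\end{equation}

\smallskip\noindent\emph{Step 2: independence on the level sets.}
For a pair $\xi$, define a probability measure $\nu_\xi$ on $\sP$ by $\int\phi\,d\nu_\xi=\Lim\int\phi(x_n)\,\tau_\xi$. We claim that $\nu_\xi=\mu$.

Let $h$ be its potential. By \eqref{eq_indep}, \eqref{eq_lap} and Green's formula,
$$
h(\zeta)=\Lim c\int\gamma_\zeta(x_n)\,\Delta\gamma_\xi(y_n)=\Lim c\int\gamma_\xi(y_n)\,\sigma_\zeta .
$$
Potentials are continuous along segments, so $h$ is bounded on $\sP$. For $\phi \in \mathcal{T}$, equations \eqref{eq_indep} and \eqref{eq_support} give
$$
\int\phi h\,d\omega=\Lim c\int\phi(x_n)\gamma_\xi(y_n)\,\Delta e(x_n).
$$
This is $O(\sqrt\ep)$ by Green's formula, \eqref{eq_small} and the Cauchy--Schwarz inequality. Likewise $\int\phi h\,d(\omega-\mu)=-\int(\phi h)'e'=O(\sqrt\ep)$ on $\sP$. The implied constants do not depend on $\omega$, so $\int\phi h\,d\mu=0$. Hence $h=0$ almost everywhere, and Lemma \ref{lem_poly} proves the claim.

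\smallskip\noindent\emph{Step 3: the derivatives are asymptotically disjoint.}
A \emph{ramp} is a function $\rho(z)=\min(\max(\log|z-q|,s_-),s_+)$ with $q \in \ol F$ and $s_-<s_+$. Ramps lie in $\mathcal{T}$. We claim that for any two ramps,
\begin{equation}\label{eq_disjoint}
\Lim\int|\rho(x_n)'|\,|\tilde\rho(y_n)'|=0 .
\end{equation}

An edge on which $\log|x_n-q|$ has slope $\pm a$ contributes mass $a$ to $\sigma_{(q,s)}$ for each value $s$ taken there. Hence $|\rho(x_n)'|^2=\int_{s_-}^{s_+}\sigma_{(q,s)}\,ds$ as measures. Put $\Theta=\int_{s_-}^{s_+}\gamma_{(q,s)}\,ds$. By \eqref{eq_indep}, \eqref{eq_lap} and Step 2,
$$
\Lim\int\gamma_\xi(y_n)\,|\rho(x_n)'|^2=\Lim\int\gamma_\xi(y_n)\,\Delta\Theta(x_n)=\Lim\int\Theta(x_n)\,\Delta\gamma_\xi(y_n)=0
$$
for every $\xi$. So the limiting distribution of $\tilde\rho(y_n)$ under $|\rho(x_n)'|^2$ is $(s_+-s_-)\tilde\rho_*\mu$. This measure is singular by Lemma \ref{lem_tent}, since the branches off the segment of $\tilde\rho$ contribute only atoms. In contrast, the limiting distribution of $\tilde\rho(y_n)$ under $|\tilde\rho(y_n)'|^2$ is a multiple of Lebesgue measure on an interval.

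Given $\kappa>0$, choose a finite union $E$ of open intervals, of total length less than $\kappa$, with $\tilde\rho_*\mu(E)>1-\kappa$. Apply the Cauchy--Schwarz inequality on $\{\tilde\rho(y_n) \in E\}$ and on its complement. This bounds the left side of \eqref{eq_disjoint} by $O(\sqrt\kappa)$ and proves the claim.

\smallskip\noindent\emph{Step 4: the contradiction.}
Ramps separate the points of $\sP$, and $\mu$ has no atoms. So there are a finite vector $\vec\rho$ of ramps and $\eta>0$ such that $\vec\rho_*\mu$ gives mass less than $1/10$ to every ball of radius $3\eta$. We fix these before choosing $\omega$. For small $\ep$, the points $z_i=\vec\rho(\zeta_i)$ satisfy condition (i) of Lemma \ref{lem_tree}.

Compactify a component of $O_j$ by its ends. Add masses $o(d^n)$ to $\sigma_{\zeta_i}$ and $\tau_{\zeta_i}$ at the ends, equal to the inward slopes of $\gamma_{\zeta_i}(x_n)$ and $c\gamma_{\zeta_i}(y_n)$ plus a common constant making them positive. By \eqref{eq_lap}, the new measures have equal total mass. The flux of the difference of any two is the absolute slope of the difference of the corresponding functions.

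Apply Lemma \ref{lem_tree} on the finite subtree spanned by the supports, with $A=\vec\rho(x_n)$ and $B=\vec\rho(y_n)$. Condition (ii) holds for large $j$ and $n$ by \eqref{eq_support}. Summing over the components gives
$$
\Lim\int\big(\|A'\|(Q+R)+\|B'\|(P+R)\big) \ge \eta/2 .
$$
Over $U_j$, each $\gamma_{\zeta_i}-\gamma_{\zeta_{i'}}$ is a constant plus a difference of two ramps with a common large $s_+$. So the terms with $P$ and $Q$ vanish by \eqref{eq_disjoint}. Since $R=|(e(x_n)-c\,e(y_n))'|$, the other terms are $O(\sqrt\ep)$ by \eqref{eq_small}. This is a contradiction for small $\ep$.

\subsection{The case where $f_w$ is polynomial-like}

Pass to a cover on which the attracting fixed point is $\infty$. Since $f$ is not a polynomial, we may assume that some $T=f^{-j_1}(\infty)$ consists of more than $2d$ disjoint sections, including $0$ and $1$.

The function $\Gamma$ extends to nearby fibres as $G(z,1)$ plus a constant. Let $\ep$ be as in the definition of polynomial-like, and fix $0<\kappa<\ep/(4d+2)$. By compactness there are a neighbourhood $U$ of $w$, an integer $j_0$ and a number $R$ such that, over $U$:
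\begin{enumerate}
\item[(i)] $\Gamma \ge -\kappa$, and $|\Gamma \circ f-d\Gamma| \le \kappa$ on $\{\Gamma \le \ep\}$;
\item[(ii)] $|f^{j_0}|>R$ on $\{\Gamma \ge \ep\}$;
\item[(iii)] $|z|<|f(z)|<\infty$ whenever $R<|z|<\infty$.
\end{enumerate}
Say that $z$ \emph{survives to time $n$} if $\Gamma(f^i(z))<\ep$ for all $i \le n$. By (i), we then have $\Gamma(f^i(z)) \le \kappa+\ep d^{i-n}$ for $i \le n$.

Let $(Z,x,y)$ be a special triple with ratio $c \in [1/d,d]$. By Proposition \ref{prop_equi}, if $Z$ is not contained in a fixed hypersurface, then $\m_x$ charges $U$ after replacing the triple by a Galois conjugate. By \eqref{eq_lap}, $\m_x=\lim d^{-n}\sigma_{(0,\log R)}$, and similarly for $y$. So (ii) and (iii) show that $x$ and $y$ survive forever on the support of $\m_x$ over $U$. There we have $|\Gamma(x_i)|,|\Gamma(y_i)| \le \kappa$ for all $i$. Note also that $\Delta\Gamma(y_i)=d^i\m_y$ off the poles of $y_i$, and likewise for $x$.

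\smallskip\noindent\emph{Step 1: a disc of positive measure.}
We find an open disc $\mathbb{D} \subset Z^\an$ over $U$ with $\m_y(\mathbb{D})>0$, on which $\Gamma(x),\Gamma(y)<\ep$.

There are countably many type II points and no atoms, so some point of the support over $U$ is not of type II. It has a neighbourhood satisfying these inequalities which is a disc or an annulus. We are done unless it is an annulus on which $\m_y$ is carried by the skeleton.

In that case, let $I_n$ be the part of the skeleton where $y$ survives to time $n$. Inductively $I_n$ is an interval. Indeed, the maximum principle and (i) show that $y_{n+1}$ has no pole over $I_n$, so $\Gamma(y_{n+1})$ is convex on $I_n$. Thus $\Gamma(y_n)$ is bounded on the convex hull of the support, uniformly in $n$. This is impossible, as its second derivative is $d^n\m_y$.

\smallskip\noindent\emph{Step 2: the iterates share their poles.}
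Suppose that $y$ survives to time $n+2$ at $t \in \mathbb{D}(\ol K)$. Let $V \ni t$ be the component of the subset of $\mathbb{D}$ where this holds. By induction and the maximum principle, $V$ is an open disc. It meets the support of $\m_y$. Otherwise $V \ne \mathbb{D}$, the functions $\Gamma(y_i)$ with $i \le n+2$ would be constant on $V$, and $y$ would also survive near $\partial V$.

We claim that $\Gamma(x_i)<\ep$ on $V$ for $i \le n$. If this holds for $i-1$, then $x_i$ has no pole in $V$. So $\Gamma(x_i)-c\,\Gamma(y_i)$ is harmonic on $V$, and hence constant. Evaluating it at a point of the support gives
$$
\Gamma(x_i) \le (1+c)\kappa+c(\kappa+\ep d^{-2})<\ep .
$$
This proves the claim, and in particular $x_n(t) \ne \infty$.

Put $j=j_0+2$. If $t \in \mathbb{D}(\ol K)$ and $x_n(t)=\infty$, we conclude that $|y_{n+j}(t)|>R$. Apart from finitely many $t$, the point $y(t)$ is preperiodic by Lemma \ref{lem_triple}, so $y_{n+j}(t)=\infty$ by (iii). By equidistribution on $Z$, all but finitely many parameters at which $x$ is preperiodic have a conjugate in $\mathbb{D}$ over a field of definition $K'$ of the triple. Therefore, outside a finite subset of $Z$ independent of $n$, every pole of $x_n$ is a pole of $y_{n+j}$. The same holds with $x$ and $y$ exchanged.

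Apply Lemma \ref{lem_abc} to $K'(Z)$. From $R_y(n) \le R_x(n+j)+O(1)$ we obtain $q_y \ge d^{-j-j_1-1}q_x$. Put $q=\min(q_x,q_y)$. For large $n$, all poles of $x_n$ and $y_n$ have order at least $q$. The set $\Sigma_n$ of their common poles satisfies
\begin{equation}\label{eq_common}
q\deg\Sigma_n \ge qR_x(n-j)-O(1) \ge c_1d^n\hh(x)-O(1), \qquad c_1=d^{-2j-2j_1-1}.
\end{equation}
The constant $c_1$ does not depend on the triple.

\smallskip\noindent\emph{Step 3: an auxiliary polynomial.}
Let $\mathcal{I}_i$ be the ideal sheaf of the scheme $(f^i \times f^i)^{-1}(\infty,\infty)$ in $(\PP_F)^2$. By flatness, $\mathcal{I}_i^m$ has colength at most $d^{2i}m^2$. Fix $J$. Belonging to $\mathcal{I}_i^{d^{J-i}}$ for all $0 \le i \le J$ imposes at most $(J+1)d^{2J}$ linear conditions. So they are satisfied by a nonzero form $\Pi$ over $F$ of bidegree $(b,b)$, where $b=\lfloor\sqrt{J+1}\,d^J\rfloor$. Shrink $X$ so that these memberships hold over $X$.

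Suppose that $\Pi(x_n,y_n) \ne 0$ on $Z$. Outside a fixed finite set, it vanishes to order at least $qd^{J-i}$ on $\Sigma_{n+i}$. Since $\sum_{i \ge i_0}d^{J-i} \le 2d^{J-i_0}$, its divisor of zeros has degree at least
$$
\frac12\sum_{i=0}^Jqd^{J-i}\deg\Sigma_{n+i}-O(1) \ge \frac{c_1}{2}(J+1)d^{J+n}\hh(x)-O(1)
$$
by \eqref{eq_common}. On the other hand, this degree is at most $(d+1)\sqrt{J+1}\,d^{J+n}\hh(x)+O(1)$.

Choose $J$ with $c_1\sqrt{J+1}>2(d+1)$. Then $\Pi$ does not depend on the triple, and $\Pi(x_n,y_n)=0$ for all large $n$. This completes the proof of Proposition \ref{prop_unif}. \qed

\section{Proof of the main theorems}\label{Sec5}

All our results follow from the next theorem, stated in the notation of Section \ref{ss:classes}.

\begin{thm}\label{thm_big}
Under Setup \ref{setup} with $F=k(S)$, if $a_0,\ldots,a_r$ are independent over $k$, then
$$
D_0 \cdots D_r \cdot H^{\dim S-r-1}>0.
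$$
\end{thm}

We argue by induction on $r$. We may assume that $k$ is countable and that the coordinate is as in Remark \ref{rmk_normal}. Replace $S$ by its generic linear section of dimension $r+1$, extending $k$ accordingly. Any $r+1$ or fewer algebraically independent functions remain so on this section, and Zariski density of the orbit is unaffected. So we may assume that $\dim S=r+1$.

The case $r=0$ is Baker's theorem. Let $r \ge 1$, and suppose for a contradiction that $D_0 \cdots D_r=0$.

\subsection{Choice of a place}

For $u \in F$, put $h_i(u)=u^*\mathcal{O}(1) \cdot \prod_{j \ne i}D_j$. Comparing polar divisors shows that $k_i=\{u:h_i(u)=0\}$ is a subfield, algebraically closed in $F$. By induction $H \cdot \prod_{j \ne i}D_j>0$. So $k_i \ne F$, and $k_i$ has transcendence degree at most $r$.

The moduli space $\mathrm{M}_d$ of rational maps of degree $d$ is an affine geometric quotient \cite{Si98}. Suppose that $\sigma(f) \in k_i$ for all $\sigma \in k[\mathrm{M}_d]$. Then $f \in k_i(z)$ by Remark \ref{rmk_normal}, so $h_i \circ f=d\,h_i$. It follows that $h_i(a_l)=D_l\prod_{j \ne i}D_j=0$ for every $l$. This gives $\delta(\{0,\ldots,r\}) \le r$, contrary to independence.

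A vector space over $k$ is not a finite union of proper subspaces. So some $\sigma \in k[\mathrm{M}_d]$ has $h_i(\sigma(f))>0$ for all $i$. Let $K$ be the algebraic closure of $k(\sigma(f))$ in $F$. As $K$ has transcendence degree one over a perfect field, $F=K(X)$ for a geometrically integral affine variety $X$. Any $r$ of the classes $D_i$ have positive product on $X$.

Let $v$ be a pole of $\sigma(f)$. A map with potential good reduction has $|\sigma| \le 1$, so no $f_w$ has potential good reduction. Having a totally ramified fixed point is a closed condition. Hence Setup \ref{setup2} holds after shrinking $X$. Let $B \subset X$ be a proper closed subset as in \eqref{eq_big} for every sum of $r$ of the classes.

\begin{lem}\label{lem_all}
If $r$ of the points $a_0,\ldots,a_r$ are preperiodic at $t \in X(\ol K) \setminus B$, then all of them are.
\end{lem}

\begin{proof}
Suppose that $a_1,\ldots,a_r$ are preperiodic at $t$. We construct subvarieties $X=Y_r \supset \cdots \supset Y_0$ through $t$ with $\dim Y_j=j$, such that $a_{j+1},\ldots,a_r$ are preperiodic on $Y_j$ and $D_0 \cdots D_j=0$ on a model of $Y_j$ over $k$.

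Given $Y_j$, the point $a_j$ is not preperiodic on it, by \eqref{eq_big}. Let $Y_{j-1}$ be a component through $t$ of the divisor given by the preperiodicity equation of $a_j(t)$. Lemma \ref{lem_det}, applied on the normalization, gives the required vanishing. For $j=0$ we get $\hh_{f_t}(a_0(t))=0$, and Baker's theorem applies.
\end{proof}

\begin{lem}\label{lem_notent}
For $\m$-almost every $w \in \Omega$, the map $f_w$ is not a tent map.
\end{lem}

\begin{proof}
Suppose that $f_w$ is a tent map. In a suitable coordinate over $\ol F$, its retraction $\theta(z)$ is the truncation of $\log|z|/\log|u|$ to $[0,1]$, where $u \in \ol F$ and $|u|_w>1$. By Abhyankar's inequality, the value group of $w$ has rational rank at most $r+1$. So $\sum_im_i\theta(a_i) \in \mathbb{Z}$ for some integers $m_i$, not all zero. Consider
$$
\Psi(z_0,\ldots,z_r)=\prod_{\pm}\sin^2\Big(\pi\sum_i\pm m_i\theta(z_i)\Big),
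$$
where the product runs over all choices of signs. At $w$, this function vanishes on the whole orbit of $(a_0,\ldots,a_r)$, whereas $\ol\Psi(w)>0$.

Multiplying by cutoffs supported in $\{|u|>1\}$, we obtain countably many test functions in this way. For each of them, let $E$ be the set of $w$ at which it vanishes on the whole orbit. By Lemma \ref{lem_all}, \eqref{eq_orbit} applies and gives $\ol\Psi=0$ almost everywhere on $E$. So the tent locus lies in a countable union of null sets.
\end{proof}

Thus Proposition \ref{prop_unif} applies. Let $W$ be the resulting hypersurface. Enlarge $B$ so that the fibres of $W$ off $B$ are curves of fixed bidegree.

\subsection{The case $r=1$}

By Lemmas \ref{lem_slice} and \ref{lem_all}, $(X,a_0,a_1)$ is a special triple. After replacing one point by an iterate, its ratio lies in $[1/d,d]$. The orbit of the new pair then eventually lies in $W$. So $a_0$ and $a_1$ are dynamically related, a contradiction.

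\subsection{The case $r \ge 2$}

Let $(Z,x,y)$ be a special triple with $Z \not\subset B$ and ratio $c \in [1/d,d]$. Infinitely many $(x_n,y_n)$ lie on one irreducible curve of bounded bidegree over $\ol{K(Z)}$. Comparing heights on this curve shows that $c$ is the ratio of the degrees of its projections. So there are finitely many possibilities for $c$. Replacing $x$ or $y$ by an iterate, we conclude that
\begin{equation}\label{eq_discrete}
\text{the ratios of special triples with $Z \not\subset B$ have no accumulation point in $(0,\infty)$.}
\end{equation}

By Lemma \ref{lem_slice}, there is a surface $Y \not\subset B$ on which $a_3,\ldots,a_r$ are preperiodic. We work on its normalization over $\ol K$. The pairwise products of $D_0,D_1,D_2$ on $Y$ are positive by \eqref{eq_big}. Choose $\lambda_i>0$ so that the classes $E_i=\lambda_iD_i$ satisfy $E_iE_j=1$ for $i \ne j$.

Fix $s$ so large that $\eta=d^{-s}\lambda_0/\lambda_1<1$. Let $\Lambda_n$ be the pullback of the diagonal by $(f^{n+s}(a_0),f^n(a_1))$. It is a divisor because $D_0D_1>0$. Each of its components $Z \not\subset H$ satisfies $E_0 \cdot Z=\eta E_1 \cdot Z$. The classes $d^{-n}\lambda_1\Lambda_n$ tend to $\eta^{-1}E_0+E_1$, and
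\begin{equation}\label{eq_excess}
(E_2-E_1)(\eta^{-1}E_0+E_1)=1 .
\end{equation}

We claim that, as $n$ varies, infinitely many components satisfy $E_2 \cdot Z>E_1 \cdot Z$. Suppose not. Fix $m$, and push $\Lambda_n$ forward to a normal model carrying $E_1^{(m)}$ and $E_2^{(m)}$. Consider the finitely many components satisfying the inequality, together with the components of $H$ on this model. By Lemma \ref{lem_prox}, their multiplicities in $\Lambda_n$ are $o(d^n)$ along a subsequence. Every other component has $(E_2^{(m)}-E_1^{(m)}) \cdot Z \le Cd^{-m}H \cdot Z$ by \eqref{eq_tate}. So the left side of \eqref{eq_excess} is at most $O(d^{-m})$, which is false for large $m$.

Next, put $M=(1+\sqrt\eta)E_1+(2+1/\sqrt\eta)E_0$. Then $M^2-2ME_2=2\sqrt\eta>0$. By \eqref{eq_big}, all but finitely many curves satisfy $E_2 \cdot Z \le M \cdot Z$. Hence some component $Z \not\subset B$ satisfies
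$$
E_1 \cdot Z<E_2 \cdot Z \le (1+4\sqrt\eta)\,E_1 \cdot Z .
$$
In particular, $a_1$ and $a_2$ have positive height on $Z$.

By Lemma \ref{lem_abc}, $a_1$ is preperiodic at infinitely many points of $Z$. At these points $a_0,a_3,\ldots,a_r$ are preperiodic too, and off $B$ so is $a_2$, by Lemma \ref{lem_all}. Thus $(Z,a_2,a_1)$ is a special triple. Its ratio exceeds $\lambda_1/\lambda_2$ and tends to $\lambda_1/\lambda_2$ as $s \to \infty$. This contradicts \eqref{eq_discrete} and proves Theorem \ref{thm_big}. \qed

\subsection{Small points and preperiodic points}

\begin{proof}[Proof of Theorem \ref{thm_gap}]
Let $S$ be a model of $K(X)$ over $k$, of dimension $r+1$. By Theorem \ref{thm_big}, \eqref{eq_big} holds for $M=\sum D_i$ and $M'=0$. A point $t \in X(\ol K)$ gives a curve $Z$ in $S$. Dividing $M \cdot Z \ge \ep H \cdot Z$ by $[K(t):K]$ gives the theorem, since $H \cdot Z/[K(t):K] \gg \max(h(t),1)$ on a dense open subset.
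\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_prep}]
(a) Suppose that the points are independent. Choose a field of definition $L_0 \subseteq L$ finitely generated over $k$, and a model $S$ of $L_0(X)$ of dimension $r+e$. Independence gives $e \ge 1$. Each $t \in \Prep$ gives a subvariety $V_t \subseteq S$ of dimension at least $e$ on which all $a_i$ are preperiodic. Their union is Zariski dense. So the generic linear section of $S$ of dimension $r+1$ contains a dense set of curves on which $\sum D_i$ has degree $0$. This contradicts Theorem \ref{thm_big} and \eqref{eq_big}.

(b) Necessity follows from (a), since $\delta(\{i\}) \ge 1$. If $\delta(\{0,1\}) \le 1$, then after a finite cover the family is pulled back from a curve over $\olfp$ by a nonconstant map. Almost all preimages of $\olfp$-points lie in $\Prep$.

Suppose that $a_0,a_1$ are related. We may assume that $a_0$ is not preperiodic, so it has positive height by Baker's theorem. It is then preperiodic at infinitely many $t$. This follows from Lemma \ref{lem_abc}, unless $f$ is conjugate to a map over $\olfp$, in which case $a_0$ takes almost all values in $\olfp$. A tail of the orbit of $(a_0,a_1)$ lies on a curve that is finite over the first factor. So for almost all of these $t$, the orbit of $a_1(t)$ is finite too.
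\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $f=g+\lambda$. Its finite fixed points are transcendental over $L$, and $g'$ is nonconstant. So their multipliers are transcendental over $L$. As $\infty$ has another preimage, $f$ is conjugate neither to a polynomial nor to a map over $L$. By Remark \ref{rmk_normal}, $\delta(\{0,1\})$ is the transcendence degree of $\olfp(\lambda,\alpha,\beta)$. By Theorem \ref{thm_prep}(b), it remains to show that $\alpha,\beta$ are unrelated if $g(\alpha) \ne g(\beta)$.

Use the place $\lambda=\infty$, and put $u_n=f^n(\beta)/f^n(\alpha)$. Since $p \nmid m$, we have $|g(z')-g(z)|=|z|^{m-1}|z'-z|$ whenever $|z|>\max(1,|z'-z|)$. Hence $|u_n-1|=|\lambda|^{-1}$ for all $n \ge 1$. Also $u_{n+1}-u_n^m \to 0$.

If the orbit lay on a curve, then $u_n$ would approach the finite set of its slopes at infinity. The limit points would form a finite set stable under $u \mapsto u^m$, so they would be roots of unity. No root of unity satisfies $|u-1|=|\lambda|^{-1}$.
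\end{proof}

\section{Colliding orbits problem}\label{Sec6}

\begin{proof}[Proof of Theorem \ref{thm_col}]
Assume that (a) and (b) fail. Use the coordinate of Remark \ref{rmk_normal}, and take a model $S$ over $k=\olfp$ as in the proof of Theorem \ref{thm_prep}. If $\dim S=1$, then (c) holds, so assume that $\dim S \ge 2$.

Since (b) fails, each equation $f^n(a_i)=b$ has finitely many solutions. The given parameters therefore yield infinitely many prime divisors $V_t \subset S$, along which $m,n \to \infty$. On the generic surface section of $S$ they cut out infinitely many curves $Z$, and
$$
(D_0+D_1) \cdot Z=(d^{-m}+d^{-n})\,D_b \cdot Z=o(H \cdot Z).
$$
By Theorem \ref{thm_big} and \eqref{eq_big}, the points $a_0,a_1$ are not independent over $k$. Neither is preperiodic, because (a) fails, so $\delta(\{i\}) \ge 1$. Hence $k(f,a_0,a_1)$ is the function field of a curve $Y$ over $k$.

Suppose that $b$ is transcendental over $k(Y)$. Then we obtain a dominant rational map from $S$ to $Y \times \PP$, which is flat on a dense open subset. The equation $f^m(a_0)=f^n(a_1)$ is nontrivial on $Y$, so $V_t$ maps to a point of $Y$. The function $b=f^m(a_0)$ is then constant on $V_t$ as well. Thus infinitely many divisors are contracted to points of a surface, which contradicts flatness. Therefore $b$ is algebraic over $k(Y)$, and (c) holds.
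\end{proof}

\end{document}
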